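\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsfonts}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\mass}{\mathbf{M}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\qed}{\hfill$\square$\medskip}

\begin{document}

\title{Ruled area-minimizing submanifolds\\ of codimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An entire area-minimizing surface in $\R^4$ with quadratic area growth is a
holomorphic curve (Micallef, 1984), and an area-minimizing hypercone bounded
by a linear subspace is flat (Hardt and Simon, 1979). We show that neither
kind of rigidity holds in codimension two and higher dimension. For every
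$n\geq 3$, the space $\R^{n+2}$ is foliated by algebraic area-minimizing
copies of $\R^n$ that are not products of a complex hypersurface with a
Euclidean space. In particular, five is the least ambient dimension in which
parallel calibrations miss an entire minimizer of Euclidean volume growth. We
also give an area-minimizing cone in $\R^7$ that is bounded by a linear
subspace with multiplicity one and has an isolated singularity, and we use it
to solve the Plateau problem for an algebraic embedding of $\CP^2$. All
examples are ruled and are given explicitly by holomorphic data.
\end{abstract}

The basic area-minimizing submanifolds of codimension two in Euclidean space
are the complex hypersurfaces and their products with Euclidean spaces. We say
that these are of \emph{complex type}. They are precisely the submanifolds of
codimension two that are calibrated, in the sense of Harvey and Lawson
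\cite{HL}, by a parallel form. Throughout, area-minimizing is meant among
integral currents. A submanifold $M^n$ is called \emph{entire} if it is
connected, oriented, properly embedded and without boundary. It has
\emph{Euclidean volume growth} if its volume in the ball of radius $R$ is
$O(R^n)$.

Micallef \cite{Mi} proved that a complete oriented parabolic stable minimal
surface in $\R^4$ is holomorphic for some orthogonal complex structure. This
applies to every entire area-minimizing surface with quadratic area growth.
The theorem has recently been revisited in \cite{CM} and \cite{EFM}, and its
extension to higher codimension has been studied in \cite{AMP}, \cite{CKM},
\cite{FS}, \cite{LW} and \cite{ST}. These holomorphicity results all concern
surfaces. If one keeps the codimension and raises the dimension, the question
becomes the following.

\medskip
\noindent\emph{Question A.} Is every entire area-minimizing submanifold
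$M^n\subset\R^{n+2}$ with Euclidean volume growth of complex type?
\medskip

\noindent For $n\geq 7$ the answer is negative, since a hyperplane then
contains the minimizing hypersurfaces of Bombieri, De Giorgi and Giusti
\cite{BDG}. Lawlor \cite{La} found many further minimizing cones. However, we
know of no earlier oriented minimizer of Euclidean volume growth in $\R^N$,
$N\leq 7$, that is not calibrated by a parallel form. To our knowledge the
question has been open in low dimensions, starting with $n=3$.

A second question comes from the Plateau problem. The boundary regularity
theorem of Hardt and Simon \cite{HS} rests on the fact that an area-minimizing
cone of codimension one, whose boundary is a linear subspace with multiplicity
one, lies in a hyperplane. In higher codimension, boundary points of density
$1/2$ are regular by Allard's theorem \cite{Al}, and regular points are dense
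in the boundary by De Lellis, De Philippis, Hirsch and Massaccesi \cite{DDHM}.
Singular boundary points do occur. But in all the examples with a known
tangent cone that we are aware of, this cone is a half-space together with a
minimizing cone without boundary. In dimension two this is always so; see
\cite{HM}.

\medskip
\noindent\emph{Question B.} Must an area-minimizing cone whose boundary is a
linear subspace with multiplicity one contain a half-space of its own
dimension?
\medskip

In this paper we answer both questions in the negative. The starting point is
an idea of Dajczer and Vlachos \cite{DV}. They produced complete non-Kaehler
austere submanifolds $M^n\subset\R^{n+2}$ by moving an $(n-2)$-dimensional
affine subspace along a surface, the motion being prescribed by isotropic
holomorphic data. We keep these rulings and these data, but we take as the
holomorphic parameter a linear coordinate of the ambient space. The direction
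of the rulings then becomes a function on the whole space, and this function
defines a calibration.
\vspace{1ex}

We now describe the construction. The complex bilinear extension of the
Euclidean inner product is denoted by $\la\,,\ra$, and a complex subspace on
which it vanishes is called \emph{isotropic}. Let $\alpha\colon\C\to\C^n$ be a
nowhere vanishing holomorphic map with $\la\alpha,\alpha\ra=0$. As in
\cite{DV}, any holomorphic map $\varphi\colon\C\to\C^{n-2}$ provides one by
\begin{equation}\label{rec}
\alpha=\left(1-\la\varphi,\varphi\ra,\;i(1+\la\varphi,\varphi\ra),\;
2\varphi\right).
\end{equation}
Given an entire function $h$, set
\begin{equation}\label{M}
M_{\alpha,h}=\{(x,z)\in\R^n\times\C:\la x,\alpha(z)\ra=h(z)\}.
\end{equation}

\begin{theorem}\label{entire}
For $n\geq 3$, the set $M_{\alpha,h}$ is an entire $(n-2)$-ruled
area-minimizing submanifold of $\R^{n+2}$ diffeomorphic to $\R^n$. Moreover:
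\begin{itemize}
\item[(i)] It is calibrated by a parallel form if and only if the image of
$\alpha$ lies in an isotropic subspace.
\item[(ii)] If the image of $\alpha$ spans $\C^n$, then it is neither a
cylinder nor contained in a hyperplane.
\item[(iii)] If $\alpha$ and $h$ are polynomial, then it has Euclidean volume
growth.
\item[(iv)] If $\la\alpha',\alpha'\ra=0$, then it is austere, that is, the
spectrum of every shape operator is symmetric about zero.
\end{itemize}
\end{theorem}

Letting $h$ range over the constants gives a foliation of $\R^{n+2}$. The
simplest leaf that is not of complex type is the cubic
\begin{equation}\label{cubic}
(1-z^2)x_1+i(1+z^2)x_2+2zx_3=0
\end{equation}
in $\R^5$. Its blow-down lies in $\{z^2(x_1-ix_2)=0\}$, which is of complex
type. Hence rigidity cannot be restored by prescribing a complex tangent cone
at infinity.

\begin{corollary}\label{sharp}
The answer to Question A is affirmative if and only if $n\leq 2$. The least
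$N$ for which $\R^N$ contains an entire area-minimizing submanifold with
Euclidean volume growth that is not calibrated by a parallel form is $N=5$.
\end{corollary}

The minimality of \eqref{M} is not new. The function $\la x,\alpha(z)\ra-h(z)$
is a harmonic morphism of a kind considered in \cite{ABB}, and regular fibers
of complex valued harmonic morphisms are minimal by a result of Baird and
Eells \cite{BE}. For $n=3$ the equation goes back to Jacobi; see \cite{BW}.
Our calibrations also have a precedent. Complex hypersurfaces of balanced
Hermitian manifolds \cite{Mic} minimize area, and orthogonal complex
structures on one Euclidean factor that depend on the point of another factor
were studied in \cite{BSV}. Lemma \ref{cal} below is a version of the
balanced condition that requires neither even dimension nor integrability.
\vspace{1ex}

To obtain submanifolds with boundary we use half-lines as rulings. Give the
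unit sphere $\Sp^2\subset\R^3$ the complex structure $v\mapsto u\times v$ at
the point $u$. Then
$$
\sigma(w)=\frac{(2w,\,1-|w|^2)}{1+|w|^2}\in\C\times\R=\R^3
$$
is a holomorphic parametrization. Let $\Sigma\subset\Sp^2\times\C^k$ be a
smooth complex hypersurface that is closed as a subset, and define
\begin{equation}\label{f}
f\colon\R\times\Sigma\to\R^3\times\C^k,\;\;\;f(t,u,z)=(tu,z).
\end{equation}
This map is proper, and it is an embedding for $t>0$. We denote by $T_\Sigma$
the current obtained by pushing forward $[0,\infty)\times\Sigma$.

\begin{theorem}\label{rays}
The current $T_\Sigma$ is area-minimizing. Up to orientation, its boundary is
the subspace $\{0\}\times\C^k$ with multiplicity equal to the degree of the
projection $\Sigma\to\C^k$.
\end{theorem}

For instance, take $k=1$ and $\Sigma=\{(\sigma(w),w^q):w\in\C\}$. If $q=1$,
then $T_\Sigma$ is congruent to one half of \eqref{cubic}. It is a smooth
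non-flat minimizer in $\R^5$ bounded by a plane. If $q\geq 2$, then $q$ smooth
sheets meet along the punctured plane, and they are cyclically permuted around
the origin. A boundary singularity of this nature, for a real analytic
boundary of multiplicity two, was first obtained by Fleschler \cite{Fl}. Here
the boundary is flat and the minimizer is explicit.

The next result answers Question B. Let $H\colon\C^2\to\R^3$ be the Hopf map
$$
H(z)=(2\bar z_1z_2,\,|z_1|^2-|z_2|^2).
$$

\begin{theorem}\label{cone}
The set
$$
C=\{(x,z)\in\R^3\times\C^2:|z|^2x=|x|H(z)\}
$$
is a five-dimensional area-minimizing cone in $\R^7$ whose boundary is
$\{0\}\times\C^2$ with multiplicity one. Its link is a smoothly embedded copy
of $\CP^2$ minus an open ball, bounded by a great three-sphere. The cone has
density $3/2$ and contains no five-dimensional half-space.

Furthermore, the cubic cone $\hat C=\{x\times H(z)=0\}$ supports an
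area-minimizing current without boundary that is not calibrated by a parallel
form.
\end{theorem}

The link of $C$ is the complex analogue of Lawson's minimal M\"obius band in
$\Sp^3$ bounded by a great circle \cite{Law}. The products $C\times\R^j$
answer Question B in every dimension $m\geq 5$. We do not know the answer for
$m=3,4$.

The cone $C$ occurs in a compact Plateau problem with real algebraic data.
Consider the map $\gamma\colon\CP^2\to\R^3\times\C^2$ given by
$$
\gamma[w_0:w]=(H(w),\bar w_0w),\;\;\;|w_0|^2+|w|^2=1.
$$

\begin{theorem}\label{plateau}
The map $\gamma$ is an embedding. Among the compactly supported integral
currents bounded by $\Gamma=\gamma(\CP^2)$ there is exactly one of least mass,
namely, the union $D$ of the segments that join $0\in\Gamma$ to the points of
$\Gamma$. Away from the origin, $D$ is a smooth submanifold with boundary. Its
tangent cone at the origin is $C$.
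\end{theorem}

Some singularity is forced here, since $\CP^2$ does not bound a compact
manifold. The content of the theorem is that there is only one, that it lies
on the boundary, and that it is modeled on $C$.

\section{The proofs}

Let $B$ be a skew-symmetric endomorphism of the oriented space $\R^N$, and set
$\beta(X,Y)=\la BX,Y\ra$. We denote by $\phi[B]$ the $(N-2)$-form determined by
$$
\phi[B]\wedge\eta=\la\beta,\eta\ra\,\mathrm{vol}
\;\;\;\mbox{for every two-form }\eta.
$$
Every $(N-2)$-form arises in this way. For an oriented subspace $E$ of
codimension two, let $e,e'$ be an orthonormal basis of $E^\perp$ that completes
a positive basis of $E$ to a positive basis of $\R^N$. We call any nonzero
complex multiple of $e+ie'$ a \emph{complex normal} to $E$.

\begin{lemma}\label{lin}
The comass of $\phi[B]$ is the operator norm $\|B\|$. If $\|B\|\leq 1$, then
$\phi[B]$ calibrates $E$ if and only if a complex normal $\zeta$ to $E$
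satisfies $B\zeta=-i\zeta$. The subspace $\ker(B+i)$ is isotropic.
\end{lemma}

\noindent\emph{Proof:} Taking $\eta=e^\flat\wedge e'^\flat$ gives
$$
\phi[B](E)=\la Be,e'\ra=-\la Be',e\ra,
$$
and the first assertion follows. If $\|B\|\leq 1$, this number equals one if
and only if $Be=e'$ and $Be'=-e$, that is, $B(e+ie')=-i(e+ie')$. Finally, if
$\zeta,\zeta'\in\ker(B+i)$, then
$$
-i\la\zeta,\zeta'\ra=\la B\zeta,\zeta'\ra=-\la\zeta,B\zeta'\ra
=i\la\zeta,\zeta'\ra.
$$
Hence $\la\zeta,\zeta'\ra=0$.\qed

In particular, if a submanifold of codimension two is calibrated by a parallel
form, then all its complex normals lie in one isotropic subspace. Reversing
the orientation conjugates the complex normals, so this necessary condition
does not depend on the orientation.
\vspace{1ex}

From now on $\R^N=\R^n\times\C^k$. Let $\mu$ be the volume form of $\R^n$, and
let $J$ and $\omega$ be the complex structure and the Kaehler form of $\C^k$.
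For a skew-symmetric endomorphism $B$ of $\R^n$ we have
\begin{equation}\label{split}
\phi[B\oplus J]=\mu\wedge\frac{\omega^{k-1}}{(k-1)!}
+\phi[B]\wedge\frac{\omega^k}{k!}.
\end{equation}
To see this, take the wedge product with a two-form $\eta$. If $\eta$ is a form
on $\C^k$, only the first term contributes, and it gives
$\la\omega,\eta\ra\,\mathrm{vol}$. If $\eta$ is a form on $\R^n$, only the
second term contributes, and it gives $\la\beta,\eta\ra\,\mathrm{vol}$. If
$\eta$ is of mixed type, both products vanish.

The next lemma is the main point. No condition is imposed on the way $B$
depends on $z$.

\begin{lemma}\label{cal}
Let $B(x,z)$ be a smooth field on $\R^n\times\C^k$ of skew-symmetric
endomorphisms of $\R^n$ with $\|B\|\leq 1$. Assume that for each fixed $z$ the
form $\phi[B(\,\cdot\,,z)]$ is closed on $\R^n$. Then $\phi[B\oplus J]$ is
closed and has comass one.

Moreover, let $B_\eps$, $\eps>0$, be such fields and set
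$\phi_\eps=\phi[B_\eps\oplus J]$. If a locally integral current $T$ of
codimension two satisfies $\phi_\eps(\vec T)\to 1$ almost everywhere with
respect to $\|T\|$ as $\eps\to 0$, then $T$ is area-minimizing.
\end{lemma}

\noindent\emph{Proof:} The comass is $\|B\oplus J\|=1$ by Lemma \ref{lin}. The
first term in \eqref{split} is parallel. In the exterior derivative of the
second term, the derivatives along $\C^k$ disappear because $\omega^k$ has top
degree on $\C^k$. The derivatives along $\R^n$ give zero by assumption.

Now let $S$ be an integral cycle with compact support in a bounded open set
$U$. Since $\phi_\eps$ is exact, we have $S(\phi_\eps)=0$. By dominated
convergence,
$$
\mass(T\llcorner U)=\lim_{\eps\to 0}\,(T\llcorner U)(\phi_\eps)
=\lim_{\eps\to 0}\,((T+S)\llcorner U)(\phi_\eps)
\leq\mass((T+S)\llcorner U),
$$
as required.\qed

\noindent\emph{Proof of Theorem \ref{entire}:}
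Set $P(x,z)=\la x,\alpha(z)\ra-h(z)$ and $M=P^{-1}(0)$. Write $\alpha=a+ib$
with $a,b$ real. Then $a$ and $b$ are orthogonal and have the same nonzero
length. Hence $P(\,\cdot\,,z)$ is an affine surjection $\R^n\to\C$ for every
$z$. It follows that $P$ is a submersion and that $M$ is a properly embedded
bundle of $(n-2)$-dimensional affine subspaces over $\C$. In particular, $M$
is diffeomorphic to $\R^n$.

Define
$$
B(z)X=\frac{\la X,a\ra b-\la X,b\ra a}{|a|^2}.
$$
This field has norm one and does not depend on $x$, so Lemma \ref{cal} applies
to it. Since $Ba=b$ and $Bb=-a$, we have $B\alpha=-i\alpha$. The vector
$\xi=(1,i)\in\R^2\otimes\C$ satisfies $J\xi=-i\xi$. As $P$ is holomorphic in
$z$, its gradient is
$$
\zeta=\operatorname{grad}\operatorname{Re}P
+i\operatorname{grad}\operatorname{Im}P=(\alpha,\,P_z\,\xi).
$$
Therefore
$$
\la\zeta,\zeta\ra=0\;\;\;\mbox{and}\;\;\;(B\oplus J)\zeta=-i\zeta.
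$$
By the first equation, $\zeta$ is a complex normal for an orientation of $M$.
By the second equation and Lemma \ref{lin}, the form $\phi[B\oplus J]$
calibrates $M$. Thus $M$ is area-minimizing.
\vspace{1ex}

\noindent $(i)$ For points $p,p'\in M$ lying over $z,z'\in\C$ we have
$$
\la\zeta(p),\zeta(p')\ra=\la\alpha(z),\alpha(z')\ra.
$$
If $M$ is calibrated by a parallel form, the left hand side vanishes
identically. Hence the image of $\alpha$ spans an isotropic subspace.
Conversely, suppose that it lies in an isotropic subspace $W$. Let $B_0$ be
the real endomorphism that equals $-i$ on $W$, equals $i$ on $\bar W$, and
vanishes on the orthogonal complement of $W\oplus\bar W$. Then the parallel
form $\phi[B_0\oplus J]$ calibrates $M$.
\vspace{1ex}

\noindent $(ii)$ There is a point $z$ at which $\alpha'$ is not a multiple of
$\alpha$. Since $\la\alpha',\alpha\ra=0$ and $\la\bar\alpha,\alpha\ra>0$, the
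vector $\alpha'$ is then not in the span of $\alpha$ and $\bar\alpha$.
Therefore $P_z=\la x,\alpha'\ra-h'$ is not constant along the ruling over $z$.

Let $(X,Y)\in\R^n\times\C$ be a constant vector. If it is everywhere tangent
to $M$, then
$$
\la X,\alpha\ra+P_zY=0\;\;\;\mbox{on }M.
$$
Restricting to the above ruling gives $Y=0$. Then $X=0$, because the image of
$\alpha$ spans $\C^n$. If instead $(X,Y)$ is everywhere normal to $M$, then
$(X,Y)=\operatorname{Re}(c\zeta)$ for some complex function $c$. The equation
$X=\operatorname{Re}(c\alpha)$ shows that $c$ is constant along the ruling,
and $\bar Y=cP_z$ shows that $c$ vanishes there. Again $(X,Y)=0$.
\vspace{1ex}

\noindent $(iii)$ Let $d$ bound the degrees of $\alpha$ and $h$, and let $M_R$
be the part of $M$ where $|x|\leq R$ and $|z|\leq R$. By \eqref{split},
$$
\mathrm{Vol}(M_R)=\int_{M_R}\mu+\int_{M_R}\phi[B]\wedge\omega.
$$
For almost every $x$ the polynomial $P(x,\,\cdot\,)$ is nonzero, so it has at
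most $d$ roots. By the area formula, the first integral is at most
$d\,v_nR^n$, where $v_j$ is the volume of the unit ball of $\R^j$. Integrating
first along the rulings shows that the second integral is at most
$\pi v_{n-2}R^n$.
\vspace{1ex}

\noindent $(iv)$ Set $\zeta_1=(0,\xi)$ and $\zeta_2=(2\alpha',P_{zz}\,\xi)$.
Then
$$
2\operatorname{Hess}P(X,Y)=\la X,\zeta_1\ra\la Y,\zeta_2\ra
+\la X,\zeta_2\ra\la Y,\zeta_1\ra.
$$
By assumption, $\zeta,\zeta_1,\zeta_2$ span an isotropic subspace. The
tangential component $\zeta_j^\top$ differs from $\zeta_j$ by a multiple of
$\zeta$, because $\la\zeta_j,\zeta\ra=0$. Hence $\zeta_1^\top,\zeta_2^\top$
also span an isotropic subspace. The complexified shape operator $A=A_\zeta$
represents the restriction of $-\operatorname{Hess}P$ to $TM$, and therefore
$A^2=0$.

Every real shape operator has the form $cA+\bar c\bar A$. The trace of an odd
power of it is a linear combination of traces of words of odd length in $A$
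and $\bar A$. A word of length one has zero trace since $A$ is nilpotent. A
longer word of odd length has two equal letters that are cyclically adjacent,
so its trace is zero as well. Thus the spectrum is symmetric.\qed

\noindent\emph{Proof of Corollary \ref{sharp}:}
Let $n\geq 3$, and take $\varphi=(z,z^2,\ldots,z^{n-2})$ in \eqref{rec}. The
polynomials $1,z,\ldots,z^{n-2},\la\varphi,\varphi\ra$ have distinct degrees.
Hence the image of $\alpha$ spans $\C^n$, which is not isotropic. By Theorem
\ref{entire}, for every constant $h$ the submanifold $M_{\alpha,h}$ is a
counterexample to Question A. For $n=3$ it lies in $\R^5$.

It remains to consider entire minimizers with Euclidean volume growth in
$\R^N$ for $N\leq 4$. Curves are straight lines. Hypersurfaces are hyperplanes
by the results of Fleming and Almgren; see \cite{Alm}. A proper surface in
$\R^4$ with quadratic area growth is parabolic, and hence it is holomorphic by
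Micallef's theorem \cite{Mi}. All of these are calibrated by parallel
forms.\qed

For the remaining proofs we take $n=3$. Here every skew-symmetric endomorphism
has the form $BX=\nu\times X$, and then $\|B\|=|\nu|$ and $\phi[B]=\nu^\flat$.
We write $\phi_\nu=\phi[B\oplus J]$. Lemma \ref{cal} applies to any smooth
field $\nu(x,z)$ with $|\nu|\leq 1$ that is a gradient in the variable $x$.

\begin{lemma}\label{tan}
Let $(t,u,z)\in\R\times\Sigma$ with $t\neq 0$. Then the map $f$ in \eqref{f}
is an immersion at this point, and its oriented tangent space is calibrated by
the constant form $\phi_u$.
\end{lemma}

\noindent\emph{Proof:} Give $u^\perp\oplus\C^k$ the complex structure
$(u\times\,\cdot\,)\oplus J$. Its Kaehler form is
$\Omega=\iota_u\mu+\omega$, and \eqref{split} becomes
$$
\phi_u=u^\flat\wedge\frac{\Omega^k}{k!}.
$$
The differential of $f$ sends $\partial_t$ to $(u,0)$. It sends a tangent
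vector $(v,w)$ of $\Sigma$ to $(tv,w)\in u^\perp\oplus\C^k$, and this map is
injective and complex linear for either sign of $t$. Thus the tangent space is
the oriented orthogonal sum of $\R u$ and a complex subspace of dimension $k$.
On the latter, $\Omega^k/k!$ is the volume form.\qed

\noindent\emph{Proof of Theorem \ref{rays}:}
We use the fields
\begin{equation}\label{nueps}
\nu_\eps=\operatorname{grad}\sqrt{|x|^2+\eps}=\frac{x}{\sqrt{|x|^2+\eps}}.
\end{equation}
The set $\{x=0\}$ has dimension $2k$, so it is null for the
$(2k+1)$-dimensional current $T_\Sigma$. At a point $f(t,u,z)$ with $t>0$ we
have $\nu_\eps\to u$. By Lemmas \ref{cal} and \ref{tan}, the current
$T_\Sigma$ is area-minimizing.

Its boundary is the push-forward of $-[\Sigma]$ by the map
$(u,z)\mapsto(0,z)$. This is a proper holomorphic map between complex
manifolds of dimension $k$. Hence it sends $[\Sigma]$ to $[\{0\}\times\C^k]$
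multiplied by the degree.\qed

\noindent\emph{Proof of Theorem \ref{cone}:}
We have $|H(z)|=|z|^2$ and $H(z)=|z|^2\sigma(z_2/z_1)$. Therefore
$$
\Sigma=\{(u,z)\in\Sp^2\times\C^2:H(z)=|z|^2u\}
$$
is the total space of the tautological line bundle over $\Sp^2=\CP^1$. It is a
closed smooth complex hypersurface, and its projection to $\C^2$ has degree
one. Since $C=f([0,\infty)\times\Sigma)$, Theorem \ref{rays} shows that $C$ is
area-minimizing with the stated boundary. It is clearly a cone.

The restriction of $f$ to $[0,\infty)\times\Sigma$ has a smooth inverse over
$C\setminus\{0\}$. Indeed, where $x\neq 0$ the inverse is given by $t=|x|$ and
$u=x/|x|$. Where $z\neq 0$ it is given by $u=H(z)/|z|^2$ and $t=\la x,u\ra$.
Hence $C\setminus\{0\}$ is a smooth submanifold with boundary, and the link is
diffeomorphic to
$$
\{(t,u,z)\in[0,\infty)\times\Sigma:t^2+|z|^2=1\}.
$$
This is a closed disc bundle of the tautological bundle, and so it is
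diffeomorphic to the complement of an open ball in $\CP^2$.

The interior of $C$ is connected and real analytic. If $C$ contained a
five-dimensional half-space, it would lie in a five-dimensional subspace. This
is impossible because $C$ contains both $\R^3\times\{0\}$ and
$\{0\}\times\C^2$.

To compute the density, use $(t,z)$ as coordinates where $z\neq 0$. The map
$u=H(z)/|z|^2$ is horizontally conformal with dilation $2/|z|$. Hence the
volume element of $C$ is $1+4t^2/|z|^2$ times the Euclidean one. Setting
$|z|=\rho\cos\theta$ and $t=\rho\sin\theta$, we find that the volume of $C$ in
the unit ball is
$$
\frac{2\pi^2}{5}\int_0^{\pi/2}
(\cos^3\theta+4\sin^2\theta\cos\theta)\,d\theta=\frac{4\pi^2}{5}.
$$
Since $v_5=8\pi^2/15$, the density is $3/2$.

Finally, $\hat C=f(\R\times\Sigma)$, and the push-forward of $\R\times\Sigma$
by the proper map $f$ is a cycle. It has multiplicity one because $f$ is
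injective where $z\neq 0$. This time we use the fields
$$
\nu_\eps=\frac{H(z)}{|z|^2+\eps},
$$
which do not depend on $x$. At $f(t,u,z)$ they converge to $u$ whenever
$z\neq 0$, and hence almost everywhere on $\hat C$. By Lemmas \ref{cal} and
\ref{tan}, the cycle is area-minimizing.

At a point $(0,z)$ with $z\neq 0$, the normal plane of $\hat C$ is
$u^\perp\subset\R^3$, and every $u\in\Sp^2$ occurs. The corresponding complex
normals span $\C^3$, which is not isotropic. By Lemma \ref{lin}, no parallel
form calibrates $\hat C$.\qed

The same argument applies to $C\times\R^j$. One takes the wedge product of the
forms $\phi_{\nu_\eps}$, with $\nu_\eps$ as in \eqref{nueps}, and the volume
form of $\R^j$.
\vspace{1ex}

\noindent\emph{Proof of Theorem \ref{plateau}:}
Let $v=(w_0,w)$ be a unit vector and let $(x,z)=\gamma[v]$. Then $|x|=|w|^2$,
and the entries of the Hermitian matrix $vv^*$ are affine functions of $|x|$,
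$x$ and $z$. Since $[v]\mapsto vv^*$ is an embedding, $\gamma$ is injective,
and it is an immersion wherever $x\neq 0$. The only point with $x=0$ is
$[1:0]$. Near it,
$$
\gamma[1:w]=\frac{(H(w),w)}{1+|w|^2},
$$
which is an immersion at $w=0$. Thus $\gamma$ is an embedding.

We claim that
$$
\Gamma=\{(x,z)\in C:|x|^2+|z|^2=|x|\}.
$$
The inclusion of $\Gamma$ in this set follows by substitution. Conversely,
take a point of the set. If $x=0$, the point is the origin. Otherwise, choose
$w$ with $H(w)=x$. Then $z=\bar w_0w$ for some $w_0\in\C$, and
$$
|w_0|^2=|z|^2/|x|=1-|w|^2.
$$
This proves the claim. It follows that
$$
D=\{(x,z)\in C:|x|^2+|z|^2\leq|x|\}=f(\tilde D),
\;\;\;\mbox{where}\;\;\;\tilde D=\{t^2+|z|^2\leq t\}.
$$
Here $\tilde D$ is a compact smooth domain in $\R\times\Sigma$. It lies in
$\{t\geq 0\}$ and meets $\{t=0\}$ only along the sphere $\{t=0,\,z=0\}$. The
map $f$ collapses this sphere to the origin and embeds its complement. Hence
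$D\setminus\{0\}$ is a smooth submanifold with boundary $\Gamma\setminus\{0\}$,
and as currents $\partial D=[\Gamma]$ for a suitable orientation. As
$\lambda\to\infty$, the dilations
$$
\lambda D=\{(x,z)\in C:|x|^2+|z|^2\leq\lambda|x|\}
$$
increase and exhaust the interior of $C$. Therefore $C$ is the tangent cone of
$D$ at the origin.

Now let $S$ be a compactly supported integral current with
$\partial S=[\Gamma]$. The set $\{x=0\}$ has dimension four, so it is null for
$S$. With $\nu_\eps$ as in \eqref{nueps} and $\nu=x/|x|$, we obtain
$$
\mass(D)=\lim_{\eps\to 0}D(\phi_{\nu_\eps})
=\lim_{\eps\to 0}S(\phi_{\nu_\eps})
=\int\phi_\nu(\vec S)\,d\|S\|\leq\mass(S).
$$
Hence $D$ has least mass.

Assume that equality holds. Then $\phi_\nu$ calibrates $S$ almost everywhere.
By Lemma \ref{lin}, the normal planes of $S$ lie in the image of
$(\nu\times\,\cdot\,)\oplus J$, so its tangent spaces contain $\nu$. Identify
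$\{x\neq 0\}$ with $(0,\infty)\times\Sp^2\times\C^2$, so that
$\nu=\partial_t$. Then the cycle $Z=S-D$ vanishes on every five-form $\theta$
supported in $\{x\neq 0\}$ that satisfies $\iota_{\partial_t}\theta=0$.

An arbitrary five-form with compact support in $\{x\neq 0\}$ can be written as
$dt\wedge\eta+\theta$ with $\iota_{\partial_t}\eta=0$ and
$\iota_{\partial_t}\theta=0$. The form
$$
\tilde\eta=\int_0^t\eta\,ds
$$
vanishes near $\{x=0\}$, so it is smooth on $\R^7$. Moreover,
$d\tilde\eta-dt\wedge\eta$ is annihilated by $\iota_{\partial_t}$. Since $Z$ is
a cycle with compact support,
$$
Z(dt\wedge\eta+\theta)=Z(d\tilde\eta)=0.
$$
Thus $Z$ vanishes outside the null set $\{x=0\}$, and hence $S=D$.\qed

\end{document}
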